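# Reaction–diffusion equations without inertial manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** The existence of inertial manifolds for dissipative reaction–diffusion equations with periodic boundary conditions is studied. A smooth scalar equation without an inertial manifold is constructed in every dimension $N\ge4$, so the Mallet-Paret–Sell theorem for $N\le 3$ is sharp. For $N\ge3$, a system is constructed whose attractor has no bi-Lipschitz embedding into a Euclidean space. In both cases the nonlinearity is read off from a controlled state. It is also shown that scalar equations with analytic nonlinearity admit a bi-Lipschitz spectral projection in every dimension.

**Key words.** inertial manifold; global attractor; Mañé projection; learning-informed nonlinearity; bilinear control

**AMS subject classifications.** 35B42, 35B41, 35K57, 37L25

## 1. Introduction

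Consider the reaction–diffusion equation
$$u_t=\Delta u+f(x,u),\qquad x\in\mathbb T^N,\quad u\in\mathbb R^m,\tag{1.1}$$
where $\mathbb T=\mathbb R/2\pi\mathbb Z$ and
$$f\in C^\infty(\mathbb T^N\times\mathbb R^m;\mathbb R^m),\qquad f(x,u)=-u\ \text{ for large }|u|.\tag{1.2}$$
It generates a semigroup $S(t)$ with a global attractor $\mathcal A$. The attractor is compact in every $C^j$ and consists of the values of all solutions that are defined and bounded as $t\to-\infty$ [17]. As phase space we allow any $X=H^\kappa(\mathbb T^N)$, $\kappa\ge0$.

An *inertial manifold* is a finite-dimensional Lipschitz submanifold of $X$ that is positively invariant, contains $\mathcal A$ and attracts all solutions exponentially. Here a Lipschitz submanifold is locally the graph of a Lipschitz map over a finite-dimensional subspace. This covers the global graphs of [4, 18] and the $C^1$ manifolds of [15]. Such a manifold reduces the long-time dynamics to an ordinary differential equation. More generally, a *Lipschitz inertial form* is a bi-Lipschitz embedding of $\mathcal A$ into some $\mathbb R^d$ that takes trajectories to solutions of an ODE with Lipschitz right-hand side [14].

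For $N\le2$, inertial manifolds exist because the spectrum of the Laplacian has arbitrarily large gaps [4, 18]. Mallet-Paret and Sell [8] obtained them for $N=3$, $m=1$ by spatial averaging. Beyond these cases, the known negative results for reaction–diffusion equations exclude only *normally hyperbolic* manifolds; see [9] for a scalar equation in dimension four and [13, 15] for systems in dimension three. Equations with no inertial manifold at all are known among abstract and nonlocal problems [2, 13] and among systems with advection [6]. As pointed out in [2, Section 5], the abstract examples leave the question open for reaction–diffusion systems, and to our knowledge it has remained so. Scalar equations are especially rigid, being order-preserving gradient flows.

We answer the question on the tori $\mathbb T^N$. Theorem 4.1 gives, for every $N\ge4$, a scalar equation with neither an inertial manifold nor a Lipschitz inertial form. Theorem 5.1 gives such a system for every $N\ge3$. Hence **all scalar equations (1.1)–(1.2) have inertial manifolds if and only if $N\le3$, and all systems do if and only if $N\le2$.**

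The method comes from the work of Dong, Hintermüller and Papafitsoros [1] on learning-informed equations. There, a nonlinearity is sampled by inserting controlled states into the equation. It is needed only on the range of the states, and it can be replaced by a smooth surrogate with a quantified effect on solutions. We use these steps for design. We first steer a state by a small control, and then read off a nonlinearity for which this state is an uncontrolled solution. States with separate ranges can be served by one and the same nonlinearity.

Other ingredients also have precedents. Passing a solution from one Fourier mode to the next goes back to Meshkov [10]; see [3] for a real-valued elliptic version. Its use against inertial manifolds, and the device of many almost equidistant points in Section 5, are due to Eden, Kalantarov and Zelik [2]; see also [6]. Long excursions near degenerate equilibria were used by Poláčik and Rybakowski [12].

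Section 2 contains the general tools, and Section 3 collects facts on oscillators and linear equations. Scalar equations are treated in Section 4 and systems in Section 5. Throughout, $\|\cdot\|$ is the $L^2$ norm.

## 2. Mathematical analysis of the general problem

We begin with two obstructions to a finite-dimensional reduction.

**Proposition 2.1.** *(i) Let $m=1$. Suppose that there are $u_n,v_n\in\mathcal A$, $\delta_n>0$ and $k_n\in\mathbb Z^N$ with $|k_n|\to\infty$ and*
$$\|\delta_n^{-1}(u_n-v_n)-\cos(k_n\cdot x)\|_{H^n}\le 1/n.\tag{2.1}$$
*Then, for every $\kappa\ge0$, $\mathcal A$ lies in no finite-dimensional Lipschitz submanifold of $X$, no bounded finite-rank operator is bi-Lipschitz on $\mathcal A$, and there is no Lipschitz inertial form.*

*(ii) Suppose that $\mathcal A$ has arbitrarily large finite subsets in which all mutual distances agree up to a fixed factor. Then $\mathcal A$ is not covered by finitely many bi-Lipschitz images of subsets of Euclidean spaces.*

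*Proof.* (i) The unit vectors $e_n=(u_n-v_n)/\|u_n-v_n\|_X$ tend weakly to zero in $X$. Along a subsequence $u_n$ and $v_n$ converge. Their limits coincide, since otherwise $e_n$ would converge strongly. A Lipschitz graph near this limit, or a bi-Lipschitz operator of finite rank, would give $1\le C\|Pe_n\|_X$ with $P$ of finite rank. This is impossible.

A Lipschitz ODE has a Lipschitz backward flow, so an inertial form would give $\|u-v\|_X\le C\|S(1)u-S(1)v\|_X$ on $\mathcal A$. Differences of trajectories in $\mathcal A$ solve linear equations whose potentials are uniformly bounded in every $C^j$. By parabolic smoothing we would obtain $1\le C\|e_n\|_{H^{\kappa-1}}\to0$.

(ii) A fixed fraction of each subset would lie in one image. Its preimage in $\mathbb R^d$ again has comparable mutual distances, and a volume count bounds its cardinality. ∎

The next lemma converts a control into a nonlinearity. It is an exact version of the sampling formula in [1, Section 4].

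**Lemma 2.2.** *Let $I$ be a bounded open interval, $\omega\subset\mathbb T^N$ open and $n\ge1$. Let $U\in C^n(\bar I\times\bar\omega)$ satisfy $\partial_sU\ge c_0>0$, and let $c\in C_c^n(I\times\omega)$. Then*
$$h(x,U(s,x)):=c(s,x),$$
*extended by zero, defines $h\in C^n_c(\mathbb T^N\times\mathbb R)$ with $\|h\|_{C^n}\le C\|c\|_{C^n}$. The constant depends only on $n$, $N$, $c_0$ and $\|U\|_{C^n}$.*

*Proof.* The map $(s,x)\mapsto(x,U(s,x))$ is a $C^n$ diffeomorphism onto an open set. The derivatives of its inverse are bounded in terms of the stated quantities. Apply the chain rule. ∎

We also need to know how errors in the nonlinearity propagate to trajectories issuing from an equilibrium.

**Lemma 2.3.** *Let $m=1$, and let $f,\tilde f\in C^{n+2}$ equal $-u$ for large $|u|$. Let $e$ be an equilibrium for $f$, let $u$ be a solution for $f$ on $(-\infty,T]$, and let $w$ solve $w_t=\Delta w+f_u(x,u)w$ there. Assume that $u-e$ and $w$ decay exponentially in $L^\infty$ as $t\to-\infty$, and that $\tilde f(x,e(x))=f(x,e(x))$. If $\delta\ge0$ and $\beta=\|\tilde f-f\|_{C^{n+2}}$ are small, then the equation with $\tilde f$ has a solution $u^\delta$ on $(-\infty,T]$ with*
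$$\|u^\delta-u-\delta w\|_{L^\infty}+\|(u^\delta-u-\delta w)(T)\|_{H^n}\le C(\delta^2+\beta),$$
*where $C$ is independent of $\delta$ and $\tilde f$.*

*Proof.* We use the Lyapunov–Perron method [5]. Choose $\gamma>0$ below both decay rates and outside the spectrum of $B=\Delta+f_u(x,e)$. On $(-\infty,-T_0]$ use the norm $\sup_te^{-\gamma t}\|\cdot\|_{L^\infty}$.

The operator $\partial_t-B$ has a right inverse bounded independently of $T_0$. It is given by variation of constants, integrating from $-\infty$ on the spectral part below $\gamma$ and from $-T_0$ on the finite-dimensional part above $\gamma$. For large $T_0$, the small perturbation $\partial_t-\Delta-f_u(x,u)$ therefore has a bounded right inverse too.

With $u^\delta=u+\delta w+d$, the equation becomes
$$(\partial_t-\Delta-f_u(x,u))d=\big[f(x,u^\delta)-f(x,u)-f_u(x,u)(\delta w+d)\big]+(\tilde f-f)(x,u^\delta).$$
The bracket is quadratic in $\delta w+d$. The last term is $\beta$-Lipschitz in $d$ and bounded by $\beta|u^\delta-e|$. The contraction principle gives $d=O(\delta^2+\beta)$. Gronwall's inequality extends this bound up to $T$, and parabolic smoothing gives the $H^n$ bound. ∎

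We close this section by showing that (2.1) cannot occur for analytic nonlinearities. The proof also explains why Section 4 needs arbitrarily long trajectories.

**Proposition 2.4.** *Let $m=1$ and let $N$ be arbitrary. Suppose that $f$ is real analytic on $\mathbb T^N\times I$, where the open interval $I$ contains all values of elements of $\mathcal A$. Then a finite-rank spectral projection $P$ of $\Delta$ satisfies $\|u-v\|\le\sqrt2\,\|P(u-v)\|$ on $\mathcal A$.*

*Proof.* Equation (1.1) is the $L^2$ gradient flow of its energy $E$. By Simon's inequality [16, Theorem 3], each equilibrium $e$ has a $C^3$ neighbourhood on which
$$|E(u)-E(e)|^{1-\vartheta}\le C\|\Delta u+f(x,u)\|$$
for some $\vartheta\in(0,\frac12]$. By compactness, the set $Z$ of energies of equilibria is finite, and $\operatorname{dist}(E(u),Z)^{1-\vartheta}\le C\|\Delta u+f(x,u)\|$ on all of $\mathcal A$ for suitable $\vartheta$ and $C$. Since $dE/dt=-\|u_t\|^2$, all trajectories in $\mathcal A$ satisfy
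$$\int_{\mathbb R}\|u_t\|\,dt\le C\int_{E(\mathcal A)}\operatorname{dist}(\tau,Z)^{\vartheta-1}d\tau<\infty .$$
Moreover, $\|u_t(t)\|_{L^\infty}\le C\|u_t(t-1)\|$. So the difference $w$ of two such trajectories solves $w_t=\Delta w+Vw$ with $\int\|V_t\|_{L^\infty}dt\le C_1$, where $C_1$ depends only on $f$.

Let $w(0)\ne0$ and put $D=(\|\nabla w\|^2-\langle Vw,w\rangle)/\|w\|^2$. Then $(\log\|w\|)'=-D$, and $D'\le\|V_t\|_{L^\infty}$ by the Cauchy–Schwarz inequality. If $D(0)>C_1$, then $w$ grows exponentially as $t\to-\infty$, which is impossible. Hence $\|\nabla w(0)\|^2\le C_2\|w(0)\|^2$. Take for $P$ the projection onto the frequencies $|k|^2\le2C_2$. ∎

## 3. A brief primer on isochronous oscillators and linear parabolic equations

The three facts below are classical in nature, and we prove them in the form needed later. A bar denotes the mean over $y\in\mathbb T$. The first uses the description of potentials with prescribed period in [7, §12].

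**Lemma 3.1.** *There are $\Theta\ge1$ and $f_0=f_0(u)$ satisfying (1.2), with $f_0(u)=u$ on $[-1,1]$, such that the following holds. For $(r,\theta)\in[0,1]\times[0,\Theta]$, the solution $\phi_{r,\theta}$ of*
$$\phi''+f_0(\phi)=0,\qquad\phi(0)=r,\quad\phi'(0)=\theta$$
*is $2\pi$-periodic, and $\overline{f_0'(\phi_{r,\Theta})}\ge12$.*

*Proof.* Let $b$ be smooth and even, with $b=0$ on $[-1,1]$, $|b'|\le1$, and $b'=1$ on $[2,\infty)$. For $\lambda\in(0,1)$ put $\Psi(\xi)=\xi+\lambda b(\xi)$. Define $F$ by $F(\Psi(\xi))=\xi^2/2$, and let $f_0=F'$. With $R^2=r^2+\theta^2>0$, the period is
$$2\int_{-R}^R\frac{\Psi'(\xi)}{\sqrt{R^2-\xi^2}}\,d\xi=2\pi,$$
because $b'$ is odd. The same substitution gives
$$\overline{f_0'(\phi_{r,\theta})}=\frac1\pi\int_{-R}^R\frac{(\xi/\Psi')'}{\sqrt{R^2-\xi^2}}\,d\xi\longrightarrow\frac12\Big(\frac1{1+\lambda}+\frac1{1-\lambda}\Big)\quad(R\to\infty).$$
Choose $\lambda$ close to $1$ and then $\Theta$ large. Finally, modify $f_0$ outside the range of these solutions to obtain (1.2). ∎

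**Lemma 3.2.** *Let $V$ be bounded and $C^1$ on $(-\infty,T]\times\mathbb T$. Then $p_t=p_{yy}+Vp$ has a positive solution on this set. Every such solution satisfies $\max_yp\le C\min_yp$ and*
$$C^{-1}\exp\int_t^{t'}\overline V\le\frac{\|p(t')\|}{\|p(t)\|}\le\exp\int_t^{t'}\max_yV\qquad(t\le t'),$$
*with $C$ depending only on $\sup|V|$. If $V\equiv1$, then $p$ is a multiple of $e^t$.*

*Proof.* The heat kernel of $\mathbb T$ at time one is bounded above and below. By comparison, $p(t,y)$ is comparable with $\bar p(t-1)$, which gives the first inequality. Existence follows by compactness from normalized positive solutions starting at times tending to $-\infty$.

The upper growth bound is the energy estimate. The lower one follows from $\frac d{dt}\overline{\log p}=\overline{(p_y/p)^2}+\overline V$. If $V\equiv1$, the Fourier coefficients obey $|\hat p_j(t)|\le\hat p_0(t)$ as $t\to-\infty$, which forces $\hat p_j=0$ for $j\ne0$. ∎

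Now write $x=(y,z)\in\mathbb T\times\mathbb T^3$. Let $\Pi$ be the orthogonal projection onto the modes $e^{\mathrm i(jy+l\cdot z)}$ with $|j|,|l|\le J$.

**Lemma 3.3.** *Let $V=V(t,y)$ satisfy $|V|,|V-1|\le M$ on $[0,T]$, and $|V-1|\le\delta$ on $[0,T']\subset[0,T]$. Let $K>0$, and let $J\in\mathbb N$ satisfy $J\ge2M$ and $J^2\ge2(K+M)$. Then there is a linear map $\mathcal R:L^2(\mathbb T^4)\to\operatorname{ran}\Pi$ with $\|\mathcal R-\Pi\|\le e^{-T'}+4\delta$ such that solutions of $v_t=\Delta v+Vv$ satisfy*
$$\mathcal Rv(0)=0\quad\Longrightarrow\quad\|v(T)\|\le e^{-KT}\|v(0)\|.$$

*Proof.* The subspace $Y$ of modes with $|l|\le J$ is invariant, and so is its orthogonal complement. On the complement the decay rate is at least $J^2-M\ge K$. On $Y$ we factor out the invertible contraction $e^{t\Delta_z}$, which commutes with $\Pi$, and consider $v_t=v_{yy}+Vv$.

A nonzero solution never vanishes. Put $\xi=\|\Pi v\|/\|(1-\Pi)v\|$. The energy estimates for the two parts give
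$$\xi'\ge(2J+1)\xi-\|V-1\|_{L^\infty}(1+\xi)^2$$
almost everywhere on $\{\xi<\infty\}$. Thus $\xi$ cannot cross the value $1$ downwards. If $\Pi v(T)=0$, then $\xi\le1$ on $[0,T]$, and so $\|v\|$ decays at a rate of at least $J^2/2-M\ge K$. Also $\xi'\ge\xi-4\delta$ on $[0,T']$, whence $\xi(0)\le e^{-T'}+4\delta$.

The data in $Y$ with $\Pi v(T)=0$ form a subspace of codimension at most $\operatorname{rank}\Pi$. By the bound on $\xi(0)$, it is the graph of an operator $\Gamma:(1-\Pi)Y\to\operatorname{ran}\Pi$ of norm at most $e^{-T'}+4\delta$. Extend $\Gamma$ by zero on the orthogonal complement of $(1-\Pi)Y$, and set $\mathcal R=\Pi-\Gamma$. ∎

## 4. Application: Scalar equations in dimension four and higher

**Theorem 4.1.** *For every $N\ge4$ there is a scalar $f$ satisfying (1.2) such that, in every phase space $H^\kappa(\mathbb T^N)$ with $\kappa\ge0$, equation (1.1) has no inertial manifold, no Lipschitz inertial form, and no finite-rank projection that is bi-Lipschitz on $\mathcal A$.*

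We shall verify (2.1). It suffices to take $N=4$, since solutions may be regarded as constant in further variables. Let $f_0$ be as in Lemma 3.1, put $C_0=\max_{r,\theta,y}|\phi_{r,\theta}'(y)|\ge1$, and represent $y$ in $[-\pi,\pi]$. The nonlinearity is assembled from blocks supported in
$$B_\rho=\{(y,z,u):\ C_0|y|<\rho/4,\ \ \rho/2<u<3\rho\}.$$

**Proposition 4.2.** *Let $n\ge1$ and $0<\rho\le1/16$. There are $h\in C_c^\infty(B_\rho)$ with $\|h\|_{C^n}\le2^{-n}$ and two solutions $u,v$ on some $(-\infty,T]$ for the nonlinearity $f_0+h$ such that*
$$3\rho/4-C_0|y|\le u,v\le9\rho/4+C_0|y|,\tag{4.1}$$
*and such that $u(T),v(T)$ satisfy (2.1) for some $\delta_n>0$ and some $|k_n|\ge n$.*

*Proof of Theorem 4.1.* Let $h_n$ be given by the proposition for $\rho_n=16^{-n}$. Then $f=f_0+\sum_nh_n$ satisfies (1.2). Consider the $n$th pair of solutions on the set $C_0|y|<\rho_j/4$. By (4.1), both are smaller than $\rho_j/2$ if $j<n$, and larger than $3\rho_j$ if $j>n$. Their graphs therefore avoid $B_{\rho_j}$ for all $j\neq n$, so they solve the equation with $f$. Being bounded, they lie in $\mathcal A$. Proposition 2.1(i) applies. ∎

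The rest of this section proves Proposition 4.2. We fix $n$, $\rho$ and an odd integer $L\ge n^2+2$. A small parameter $\varepsilon>0$ is chosen afterwards. Until then, constants are independent of $\varepsilon$ but may depend on all other choices.

### 4.1. Existence of a slowly moving controlled state

Let $I=(-2,L+2)$. Choose smooth $(L+5)$-periodic functions $a(s)$, $r(s)\in[0,1]$ and $\theta(s)\in[0,\Theta]$ as follows.

- $r(s)=\rho\big(1+\frac{s+2}{L+4}\big)$ on $I$.
- $a(s)=s+1$ near $-1$, $a>0$ on $(-1,0]$, and $a=1$ on $[0,L+1]$.
- $\theta=\Theta$ on $[-2,0]$. Further, $\theta=0$ near each of $1,\dots,L$, and on $[i,i+1]$ for odd $i$ with $1\le i<L$.

Write $\phi(s,y)=\phi_{r(s),\theta(s)}(y)$. For even $i$ with $2\le i<L$ we take $\theta=\Theta$ on so large a part of $[i,i+1]$ that
$$\int_i^{i+1}\overline{f_0'(\phi)}\,ds\ge11.\tag{4.2}$$

Although $\theta$ oscillates, $\partial_s\phi(s,0)=r'$ is a positive constant on $I$. So there is $\eta>0$ with $C_0\eta\le\rho/8$ and
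$$\partial_s\phi\ge r'/2\quad\text{on }\bar I\times[-\eta,\eta].\tag{4.3}$$
All controls will act in $\omega=(-\eta,\eta)\times\mathbb T^3$, where (4.3) makes Lemma 2.2 available.

The kernel of $\partial_y^2+f_0'(\phi(s,\cdot))$ on $\mathbb T$ is spanned by $\partial_r\phi_{r,\theta}$ and $\partial_\theta\phi_{r,\theta}$. Its dimension is always two, so the nonzero eigenvalues stay away from zero uniformly in $s$. Fix a small nonzero $\chi\in C_c^\infty(-\eta,\eta)$ with $\chi\ge0$. Subtracting $\chi$ lowers each eigenvalue by at most $\max\chi$. It does so strictly, because eigenfunctions cannot vanish on an interval. Hence
$$A(s)=\partial_y^2+f_0'(\phi(s,\cdot))-\chi$$
has an inverse on $L^2(\mathbb T)$ that is bounded uniformly in $s$.

**Lemma 4.3.** *For small $\varepsilon$ there is $U(s,y)$, periodic in both variables, with $\|U-\phi\|_{C^{n+4}}=O(\varepsilon)$, $U(-1,\cdot)=\phi(-1,\cdot)$ and*
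$$\varepsilon a\,\partial_sU=U_{yy}+f_0(U)+c,\qquad c:=-\chi\,(U-\phi).\tag{4.4}$$

*Proof.* We use energy estimates on the $(s,y)$-torus, in the spirit of [11]. With $U=\phi+v$ and $\mathcal L=\varepsilon a\partial_s-A$, the equation reads
$$\mathcal Lv=-\varepsilon a\,\partial_s\phi+f_0(\phi+v)-f_0(\phi)-f_0'(\phi)v.\tag{4.5}$$
For smooth $v$, integration by parts gives
$$\|(\varepsilon a\partial_s+A)v\|^2=\varepsilon^2\|av_s\|^2+\|Av\|^2-\varepsilon\langle(aA)'v,v\rangle\ge(1-C\varepsilon)\|Av\|^2 .$$
Since $\mathcal L^*=-(\varepsilon a\partial_s+A)-\varepsilon a'$, we get $\|v\|\le C\|\mathcal L^*v\|$. By duality, $\mathcal L$ has a right inverse on $L^2$, in the sense of distributions, that is bounded uniformly in $\varepsilon$.

Fix an integer $\ell$ with $2\ell\ge n+6$, and let $\Lambda=(1-\nu^2\partial_s^2-\nu^2\partial_y^2)^\ell$. By Leibniz' rule, $\Lambda\mathcal L\Lambda^{-1}-\mathcal L$ has norm $O(\nu+\varepsilon)$ on $L^2$. For a small fixed $\nu$, a Neumann series yields a uniformly bounded right inverse of $\mathcal L$ on $H^{2\ell}$. The contraction principle in this algebra solves (4.5) with $\|v\|_{H^{2\ell}}=O(\varepsilon)$. At $s=-1$, equation (4.5) reads $Av=O(v^2)$, so $v=0$ there. ∎

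Let $s(t)$ solve $s'=\varepsilon a(s)$, $s(0)=0$. Then $s(t)\to-1$ exponentially as $t\to-\infty$, and $s=\varepsilon t$ for $0\le\varepsilon t\le L+1$. Functions of $s$ are from now on also regarded as functions of $t$. Put
$$q=\partial_sU,\qquad V=f_0'(U)+\partial_sc/q,$$
where the quotient is zero for $|y|\ge\eta$. By (4.3), $q\ge r'/4$ on $\bar I\times[-\eta,\eta]$. Hence $\|q\|$ is bounded above and below, and $V=f_0'(\phi)+O(\varepsilon)$ in $C^{n+3}$. Differentiating (4.4) gives
$$q_t=q_{yy}+Vq\qquad\text{for }0\le\varepsilon t\le L+1 .$$
Let $p$ be a positive solution of the same equation on $(-\infty,(L+1)/\varepsilon]$, as in Lemma 3.2.

### 4.2. Growth rates of the linearized modes

Every positive integer congruent to $1$ modulo $4$ is a sum of three squares. This is where $N\ge4$ is used. For $1\le i\le L$ choose $k_i\in\mathbb Z^3$ with
$$|k_i|^2=2i+3\quad(i\text{ odd}),\qquad|k_i|^2=2i-3\quad(i\text{ even}).\tag{4.6}$$
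Put $t_i=i/\varepsilon$ and $\sigma=e^{-1/\varepsilon}$. The functions
$$w_i=p\,e^{-|k_i|^2t}\cos(k_i\cdot z)\quad(i\text{ odd}),\qquad w_i=q\,e^{-|k_i|^2t}\cos(k_i\cdot z)\quad(i\text{ even},\ t\ge0)$$
solve $w_t=\Delta w+Vw$. We record three of their properties.

First, $\overline V\ge11$ for $t\le0$, while $|k_1|^2=5$. So $w_1$ decays exponentially as $t\to-\infty$.

Second, each mode is outgrown by its successor:
$$\frac{\|w_i(t_{i+1})\|}{\|w_i(t_i)\|}\le C\sigma^3\,\frac{\|w_{i+1}(t_{i+1})\|}{\|w_{i+1}(t_i)\|},\qquad1\le i<L.\tag{4.7}$$
Indeed, for odd $i$ we have $V=1+O(\varepsilon)$ on $[t_i,t_{i+1}]$. So $\|p\|$ grows by a factor of at most $C\sigma^{-1}$, while $|k_{i+1}|^2=|k_i|^2-4$. For even $i$, it grows by a factor of at least $C^{-1}\sigma^{-11}$ by (4.2), while $|k_{i+1}|^2=|k_i|^2+8$.

Third, $\phi=r(s)\cos y$ near $s=i$. Thus $V=1+O(\varepsilon)$ and $q=r'\cos y+O(\varepsilon)$ on a time interval of length comparable to $1/\varepsilon$ centred at $t_i$. By Lemma 3.2 and parabolic compactness, $p(t_i+\cdot)/\|p(t_i)\|$ tends to a multiple of $e^t$. Hence, as $\varepsilon\to0$, the function $w_i(t_i+\cdot)/\|w_i(t_i)\|$ converges in $C([0,1];H^n)$ to a positive multiple of
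$$w_i^0=e^{(1-|k_i|^2)t}\cos(k_i\cdot z)\quad(i\text{ odd}),\qquad w_i^0=e^{-|k_i|^2t}\cos y\,\cos(k_i\cdot z)\quad(i\text{ even}).\tag{4.8}$$

### 4.3. Controllability of the low modes

At time $t_i$ we want to add a small multiple of $w_{i+1}$ to $w_i$ and remove all slowly decaying errors. The potential cannot be changed freely for this purpose, since it must come from a nonlinearity. As shown in Section 4.4, changing $q$ to $q+G$ with $G$ supported in $\omega$ changes $V$ by
$$Q[G]=\frac{(\partial_t-\Delta-V)G}{q+G}.$$
The next lemma shows that these changes suffice. Let $\mathcal H=\partial_t-\Delta-1$.

**Lemma 4.4.** *Fix $i$ and $J$. For $G\in C_c^\infty((0,1)\times\omega)$, let $v$ solve $\mathcal Hv=w_i^0\,\mathcal HG/\cos y$ with $v(0)=0$. Then the map $G\mapsto\Pi v(1)$ is onto $\operatorname{ran}\Pi$.*

*Proof.* Suppose that a nonzero element of $\operatorname{ran}\Pi$ is orthogonal to the range. Let $\zeta$ solve $\mathcal H^*\zeta=0$ with this element as its value at $t=1$. Integration by parts gives
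$$\mathcal H^*(\zeta w_i^0/\cos y)=0\quad\text{in }(0,1)\times\omega.\tag{4.9}$$
Write $k=k_i$ and $\zeta=\sum_l\zeta_l(t,y)e^{\mathrm il\cdot z}$. Among the finitely many $l$ with $\zeta_l\not\equiv0$, choose one maximizing $k\cdot l$. Then $\zeta_{l+2k}=0$, and $k\cdot l\ge0$ because $\zeta$ is real. We take the coefficient of $e^{\mathrm i(l+k)\cdot z}$ in (4.9) and use $(\partial_t+\partial_y^2+1-|l|^2)\zeta_l=0$. For $|y|<\eta$ this gives
$$(|k|^2+k\cdot l)\,\zeta_l=0\qquad(i\text{ even}),$$
$$\tan y\;\partial_y\zeta_l=(\gamma-\tan^2y)\,\zeta_l,\quad\gamma=|k|^2+k\cdot l-1\ge4\qquad(i\text{ odd}).$$
In both cases $\zeta_l(t,0)=\partial_y\zeta_l(t,0)=0$ on $(0,1)$. For odd $i$, this follows by evaluating the identity and its $y$-derivative at $y=0$. But
$$\zeta_l=\sum_{j=0}^Je^{(j^2+|l|^2-1)t}(\alpha_j\cos jy+\beta_j\sin jy).$$
Independence of the exponentials gives $\alpha_j=j\beta_j=0$. So $\zeta_l=0$, a contradiction. ∎

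**Proposition 4.5.** *For small $\varepsilon$ there is $G\in C_c^\infty((t_1,t_L)\times\omega)$, of size $O(\sigma)$ in each $C^j$, with the following property. The solution of*
$$w_t=\Delta w+(V+Q[G])w,\qquad w=w_1\ \text{ for }t\le t_1,\tag{4.10}$$
*satisfies $\|\mu^{-1}w(t_L+1)-\cos(k_L\cdot z)\|_{H^n}\to0$ as $\varepsilon\to0$, for suitable $\mu=\mu(\varepsilon)>0$.*

*Proof.* Put $M=\sup|f_0'|+2$ and $K=M+\max_i|k_i|^2+3$. Fix $J$ as in Lemma 3.3. On each interval $[t_i+1,t_{i+1}]$ that lemma gives an operator $\mathcal R_i$, and $\|\mathcal R_i-\Pi\|\to0$ as $\varepsilon\to0$.

We define $G$ successively on the intervals $(t_i,t_i+1)$, $1\le i<L$, and set it to zero elsewhere. The induction hypothesis is that
$$\big\|\mu_i^{-1}w(t_i)-w_i(t_i)/\|w_i(t_i)\|\big\|\le\sigma\quad\text{for some }\mu_i>0.\tag{4.11}$$
It holds for $i=1$. Assume it for some $i<L$, and put $\hat w_j=w_j/\|w_j(t_i)\|$ for $j=i,i+1$.

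By Lemma 4.4 there is a finite-dimensional space $\mathcal G_i$ of test functions, independent of $\varepsilon$, that is mapped isomorphically onto $\operatorname{ran}\Pi$. For small $g\in\mathcal G_i$, continue $w$ with $G(t)=g(t-t_i)$ and define
$$\Phi(g)=\mathcal R_i\big(\mu_i^{-1}w-\hat w_i-\sigma\hat w_{i+1}\big)(t_i+1).$$
By (4.11), $\Phi(0)=O(\sigma)$. Since $q\ge r'/4$ in $\omega$, the map $\Phi$ is bounded in $C^2$ on a fixed ball, uniformly in $\varepsilon$. By (4.8), (4.11) and $\mathcal R_i\to\Pi$, its derivative $\Phi'(0)$ converges to a positive multiple of the isomorphism just mentioned. The inverse function theorem gives a zero $g=O(\sigma)$, which we use to define $G$.

On $[t_i+1,t_{i+1}]$ we now have
$$\mu_i^{-1}w=\hat w_i+\sigma\hat w_{i+1}+d,\qquad d_t=\Delta d+Vd,$$
with $\mathcal R_id(t_i+1)=0$ and $\|d(t_i+1)\|\le C$. Lemma 3.3 gives $\|d(t_{i+1})\|\le C\sigma^K$. Lemma 3.2 and the bounds on $q$ give $\|\hat w_{i+1}(t_{i+1})\|\ge C^{-1}\sigma^{K-3}$. Together with (4.7),
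$$\|(\hat w_i+d)(t_{i+1})\|\le C\sigma^2\,\|\sigma\hat w_{i+1}(t_{i+1})\|.$$
For small $\varepsilon$ this proves (4.11) for $i+1$.

There are only $L-1$ steps, so all sufficiently small $\varepsilon$ serve for each of them. Finally, $L$ is odd. The assertion follows from (4.11) for $i=L$, smoothing on $[t_L,t_L+1]$, and (4.8). ∎

### 4.4. Reading off the nonlinearity

*Proof of Proposition 4.2.* With $G$ from Proposition 4.5, define for $s\in\bar I$
$$\tilde U(s,x)=U(s,y)+\varepsilon\int_{-\infty}^{s/\varepsilon}G(t,x)\,dt,\qquad\tilde c=\varepsilon a\,\partial_s\tilde U-\Delta\tilde U-f_0(\tilde U).$$
The difference $\tilde U-U$ is exponentially small in each $C^j$. It vanishes for $s\le1$ and for $x$ outside a compact subset of $\omega$. Thus $\tilde c=O(\varepsilon)$ in $C^{n+2}$, and $\tilde c$ vanishes for $x$ outside a compact subset of $\omega$. Moreover, $\partial_s\tilde U=q+G\ge r'/8$ on $\bar I\times\bar\omega$.

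Take $\psi\in C_c^\infty(I)$ equal to one near $[-1,L+1]$. Lemma 2.2 yields $h_*\in C_c^{n+2}(B_\rho)$ with
$$h_*(x,\tilde U(s,x))=\psi(s)\,\tilde c(s,x),\qquad\|h_*\|_{C^{n+2}}=O(\varepsilon).$$
Put $T=t_L+1$. Then $u_*(t,x)=\tilde U(s(t),x)$ solves the *autonomous* equation with nonlinearity $f_*=f_0+h_*$ on $(-\infty,T]$. As $t\to-\infty$ it converges exponentially to the smooth equilibrium $e=\phi(-1,\cdot)$, and $h_*(x,e(x))=0$.

Along this solution,
$$\partial_uf_*(x,u_*)=f_0'(\tilde U)+\partial_s\tilde c/\partial_s\tilde U .$$
For $s\le1$, and outside $\omega$, this equals $V$. At all other points $a=1$, and it equals
$$\frac{(\partial_t-\Delta)(q+G)}{q+G}=V+Q[G].$$
So (4.10) is exactly the linearization along $u_*$, and its solution $w$ decays exponentially as $t\to-\infty$.

Now fix $\varepsilon$ so small that $\|h_*\|_{C^n}<2^{-n}$, that $|\tilde U-\phi|\le\rho/8$, and that the error in Proposition 4.5 is below $1/(2n)$.

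It remains to replace $h_*$ by a smooth surrogate. Let $h^\sharp$ be a mollification of $h_*$. Let $\psi_1\in C_c^\infty(\rho/2,3\rho)$ equal one on $[3\rho/4,9\rho/4]$, and set
$$h(x,u)=h^\sharp(x,u)-\psi_1(u)\,h^\sharp(x,e(x)).$$
Given $\delta>0$, a sufficiently fine mollification gives $h\in C_c^\infty(B_\rho)$, $h(x,e(x))=0$ and $\|h-h_*\|_{C^{n+2}}\le\delta^2$.

Apply Lemma 2.3 twice, with the parameters $\delta$ and $0$. This gives solutions $u=u_*+\delta w+O(\delta^2)$ and $v=u_*+O(\delta^2)$ for the nonlinearity $f_0+h$. For small $\delta$ we have $\|h\|_{C^n}\le2^{-n}$. Both solutions satisfy (4.1), because $|\phi-r(s)|\le C_0|y|$ and $\rho\le r\le2\rho$ on $I$. At time $T$ they satisfy (2.1) with $\delta_n=\delta\mu$ and the frequency $(0,k_L)$, whose length is at least $n$. ∎

## 5. Application: Systems in dimension three

In a system, two components can take the roles of $p$ and $q$, so the variable $y$ is not needed. This saves one dimension and allows a stronger conclusion.

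**Theorem 5.1.** *For every $N\ge3$ there is $f$ satisfying (1.2) with $m=7$ such that, in every $H^\kappa$, the attractor lies in no finite-dimensional manifold with bi-Lipschitz charts and has no bi-Lipschitz embedding into a Euclidean space. In particular, there is no inertial manifold and no Lipschitz inertial form. With $m=13$, one can take $f$ independent of $x$.*

*Proof.* We may assume $N=3$. Write $u=(r,\theta,\xi,W_0,W_1)\in\mathbb R^3\times\mathbb C^2$. All solutions below stay in $|u|\le20$. On $|u|\le21$ we take
$$f=(0,0,0,0,\theta W_1)+\sum_nh_n,$$
and a fixed cutoff outside $|u|\le20$ then ensures (1.2). The block $h_n$ will be supported in $\rho<r<2\rho$, where $\rho=2^{-n}$, and will tend to zero in $C^n$ as $\varepsilon\to0$. For each $n$ we take $\varepsilon$ so small that $\|h_n\|_{C^n}\le2^{-n}$.

Fix $n$ and an odd $L$ with $(L-1)^2-1>(4n^2+12n)L$. Take $I$, $r(s)$, $a(s)$, $s(t)$, $t_i$, $k_i$ and $\sigma$ as in Section 4, with $a$ now compactly supported in $I$. Let $\theta(s)\in[0,12]$ be smooth and equal to $12$ for $s\le0$. For $1\le i<L$, let $\int_i^{i+1}\theta\,ds$ equal $1$ if $i$ is odd and $11$ if $i$ is even.

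*The components $r$ and $\theta$.* Let the first two components of $h_n$ be $\varepsilon a(s)r'(s)$ and $\varepsilon a(s)\theta'(s)$, regarded as functions of $r$. Then $r(s(t))$ and $\theta(s(t))$ are spatially constant solutions. Along them, any smooth function of $t$ with compact support in $(0,t_L)$ can be read as a function of $r$. Each derivative then costs a factor $C/\varepsilon$.

*The components $W_0$ and $W_1$.* Put
$$w_i=\gamma_i\,b_i(t)\,e^{-|k_i|^2t+\mathrm ik_i\cdot x},$$
where $b_i=\exp\int_0^t\theta$ for odd $i$ and $b_i=1$ for even $i$. Choose the constants $\gamma_i>0$ so that $|w_1(0)|=\sigma^{12L}$ and $|w_{i+1}(t_i)|=\sigma|w_i(t_i)|$. By (4.6),
$$|w_i(t_{i+1})|=\sigma^2|w_{i+1}(t_{i+1})|,\qquad|w_L(t_L)|\le\sigma^{\sum_{i=2}^L|k_i|^2}\le\sigma^{(L-1)^2}.\tag{5.1}$$

Let $\psi_i(t)$ be a smooth cutoff that rises from $0$ to $1$ on $[t_{i-1},t_{i-1}+1]$ and returns to $0$ on $[t_{i+1},t_{i+1}+1]$. For $i=1$, take instead $\psi_1=1$ up to time $t_2$. For $t\le t_L$ set
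$$W_0=\sum_{i\text{ even}}\psi_iw_i,\qquad W_1=\sum_{i\text{ odd}}\psi_iw_i .$$
Each term has modulus at most one, and at most two terms of each sum are nonzero at any time.

The pair $W=(W_0,W_1)$ solves the unperturbed equations except on the intervals $[t_i,t_i+1]$. There, one component equals $w_i$, which has no zeros. The other has the residual $\psi_{i-1}'w_{i-1}+\psi_{i+1}'w_{i+1}$, with the first term absent for $i=1$. The residual equals $B_i(t,x)w_i$, and $B_i=O(\sigma)$ in each $C^j$ by (5.1) and the choice of the $\gamma_i$. We include the $B_i$, read as functions of $(r,x)$, as off-diagonal linear coefficients in $h_n$. Then $(j/n)W$ is an exact solution for each $j=1,\dots,n$.

*The component $\xi$.* Choose a nonzero $\psi\in C_c^\infty(0,1)$ with $\psi\ge0$. Choose $\pi_j\in C_c^\infty(0,\infty)$ equal to one at $j/n$ and to zero at the other multiples of $1/n$. The $\xi$-component of $h_n$ is
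$$\sum_{j=1}^n\delta_j\,\psi(t)\,\pi_j\big(|W_1|/|w_1(t)|\big)\cos((n+j)x_1),$$
with $t$ read as a function of $r$. Along $(j/n)W$ only the $j$th term acts. Let $\xi_j$ be the resulting solution that vanishes for $t\le0$. Choose $\delta_j$ so that
$$\xi_j(t_L)=d\cos((n+j)x_1),\qquad d=\sigma^{(L-1)^2-1}.$$
Then $\delta_j\le Cd\,\sigma^{-4n^2L}$. The $C^n$ norm of this component is at most $C\varepsilon^{-n}d\,\sigma^{-(4n^2+12n)L}$, which tends to zero by the choice of $L$.

We have constructed $n$ bounded solutions on $(-\infty,t_L]$ that meet no other block. Their values at $t_L$ lie in $\mathcal A$ and share the same $r$ and $\theta$. By (5.1), $\|W(t_L)\|_{H^n}\le d$ for small $\varepsilon$. So for $n\ge\kappa$ all their mutual $H^\kappa$ distances are comparable with $dn^\kappa$, with constants depending only on $\kappa$. Proposition 2.1(ii) and the compactness of $\mathcal A$ give the assertion for $m=7$.

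To remove $x$, add an unknown $\zeta\in\mathbb C^3$ that obeys $\zeta_t=\Delta\zeta+\zeta$ in the region $|\zeta|\le2$, $|u|\le20$. This equation has the equilibrium $(e^{\mathrm ix_1},e^{\mathrm ix_2},e^{\mathrm ix_3})$, which embeds $\mathbb T^3$ into $\mathbb C^3$. Extend $f$ smoothly from the embedded torus to a function of $(\zeta,u)$, and cut off as before. The solutions above persist. ∎

## 6. Conclusion

Reading off nonlinearities from controlled states shows that the known existence theorems for inertial manifolds on $\mathbb T^N$ reach the largest possible dimensions: three for scalar equations and two for systems. Neither a gradient structure nor a comparison principle guarantees a Lipschitz reduction. By Proposition 2.4, analyticity does restore a bi-Lipschitz projection in the scalar case.

Several questions remain. We have not treated Dirichlet or Neumann problems. In the scalar case we exclude Lipschitz submanifolds and Lipschitz inertial forms, but not a bare nonlinear bi-Lipschitz embedding of the attractor, which Theorem 5.1 rules out for systems. We also do not know whether analytic scalar equations in dimension four always have an inertial manifold.

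## References

1. G. Dong, M. Hintermüller, K. Papafitsoros, *Optimization with learning-informed differential equation constraints and its applications*, arXiv:2008.10893.
2. A. Eden, V. Kalantarov, S. Zelik, *Counterexamples to regularity of Mañé projections in the theory of attractors*, Russian Math. Surveys 68 (2013), 199–226; arXiv:1108.0217.
3. N. D. Filonov, S. T. Krymskii, *On the Landis conjecture in a cylinder*, arXiv:2311.14491.
4. C. Foias, G. R. Sell, R. Temam, *Inertial manifolds for nonlinear evolutionary equations*, J. Differential Equations 73 (1988), 309–353.
5. D. Henry, *Geometric Theory of Semilinear Parabolic Equations*, Springer, 1981.
6. A. Kostianko, S. Zelik, *Inertial manifolds for 1D reaction-diffusion-advection systems. Part II: periodic boundary conditions*, arXiv:1702.08559.
7. L. D. Landau, E. M. Lifshitz, *Mechanics*, 3rd ed., Pergamon, 1976.
8. J. Mallet-Paret, G. R. Sell, *Inertial manifolds for reaction diffusion equations in higher space dimensions*, J. Amer. Math. Soc. 1 (1988), 805–866.
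9. J. Mallet-Paret, G. R. Sell, Z. Shao, *Obstructions to the existence of normally hyperbolic inertial manifolds*, Indiana Univ. Math. J. 42 (1993), 1027–1055.
10. V. Z. Meshkov, *On the possible rate of decay at infinity of solutions of second order partial differential equations*, Math. USSR-Sb. 72 (1992), 343–361.
11. J. Moser, *A rapidly convergent iteration method and non-linear partial differential equations I*, Ann. Scuola Norm. Sup. Pisa 20 (1966), 265–315.
12. P. Poláčik, K. P. Rybakowski, *Nonconvergent bounded trajectories in semilinear heat equations*, J. Differential Equations 124 (1996), 472–494.
13. A. V. Romanov, *Three counterexamples in the theory of inertial manifolds*, Math. Notes 68 (2000), 378–385.
14. A. V. Romanov, *Finite-dimensional limiting dynamics for dissipative parabolic equations*, Sb. Math. 191 (2000), 415–429.
15. A. V. Romanov, *On the hyperbolicity properties of inertial manifolds of reaction–diffusion equations*, Dyn. Partial Differ. Equ. 13 (2016); arXiv:1602.08953.
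16. L. Simon, *Asymptotics for a class of non-linear evolution equations, with applications to geometric problems*, Ann. of Math. 118 (1983), 525–571.
17. R. Temam, *Infinite-Dimensional Dynamical Systems in Mechanics and Physics*, 2nd ed., Springer, 1997.
18. S. Zelik, *Inertial manifolds and finite-dimensional reduction for dissipative PDEs*, Proc. Roy. Soc. Edinburgh Sect. A 144 (2014), 1245–1327.
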